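\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\let\eps=\varepsilon
\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbE}{{\mathbb E}}
\newcommand{\bbH}{{\mathbb H}}
\newcommand{\bbP}{{\mathbb P}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\caC}{{\mathcal C}}
\newcommand{\caE}{{\mathcal E}}
\newcommand{\caM}{{\mathcal M}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\spec}{\operatorname{spec}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\free}{_{\mathrm{free}}}
\newcommand{\reg}{^{\mathrm{reg}}}
\newcommand{\exc}{^{\mathrm{exc}}}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lma}[thm]{Lemma}
\newtheorem{defin}{Definition}

\begin{document}

\title[Hall plateaus in a weak magnetic field]{Quantum Hall plateaus for a lattice Schr\"odinger operator with disorder much larger than the Landau gap}
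\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We consider the Anderson model on $\bbZ^2$ with coupling $\lambda$ in a weak magnetic field $B$. Existing proofs of the integer quantum Hall effect need $\lambda\lesssim B$. For high Landau levels we reach couplings of order $\sqrt B$. Whenever the cyclotron frequency $\Omega$ and the scattering time $\tau$ satisfy $\Omega\tau>\pi/2$, we prove localization up to the band edges predicted by the self-consistent Born approximation, compute the quantized Hall conductance between the bands, and find a delocalized energy in every band. For Gaussian disorder and any value of $\Omega\tau$ we also prove Ando's law for the density of states. This gives the Dingle factor and shows that the band edges, and the value $\pi/2$ at which the bands merge, are exact. The main tool is a two-resolvent estimate with an exceptional set, which makes the potential act like a free semicircular variable.
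\end{abstract}

\maketitle

\section{Introduction}
\noindent The simplest description of the integer quantum Hall effect is a single electron on a square lattice, exposed to a perpendicular magnetic field and to impurities. Its Hamiltonian on $\ell^2(\bbZ^2)$ is
\begin{equation}
\label{ham}
H=H_B+\lambda V,\qquad (H_B\psi)(x)=-\sum_{y\sim x}e^{iB(x_1y_2-x_2y_1)/2}\psi(y).
\end{equation}
The sum runs over the four neighbors of $x$, and $B>0$ is the flux per plaquette. The values $V_x$ of the potential are i.i.d.\ with mean zero and variance one. We assume that they are Gaussian, or that they have a bounded density with compact support.

For small $B$ the spectrum of $H_B$ clusters at Landau levels, whose distance is the cyclotron frequency $\Omega\sim B$. Disorder broadens the levels into bands. Hall plateaus are explained by localization of the states between the bands. Since the Hall conductance changes from one plateau to the next, each band must contain an energy at which localization breaks down.

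The topological part of this picture is well understood \cite{kunz,bes,ag}. For continuum models, localization between Landau levels was proved in \cite{ch,wang}, and delocalization by Germinet, Klein and Schenker \cite{gks}; see \cite{gkm} for unbounded potentials. The closest result for (\ref{ham}) is that of Becker and Han \cite{bh}, who treat weak fields and small disorder near the ends of the spectrum. In these works, and in all others known to us, the typical size of the potential is less than the Landau gap, which here means $\lambda\lesssim B$.

Physically, this is not the relevant condition. What should be compared with $\Omega$ is the scattering rate $1/\tau\sim\lambda^2$, so Landau levels should survive until $\lambda\sim\sqrt B$. The potential at a typical site then exceeds the Landau gap by a factor $B^{-1/2}$. The accepted theory of this regime is the self-consistent Born approximation of Ando and Uemura \cite{au,ando}, which is believed to be exact for high levels and short-range disorder (see \cite{rs}). It predicts sharp band edges, bands that merge at $\Omega\tau=\pi/2$, and oscillations of the density of states damped by Dingle's factor $e^{-\pi/\Omega\tau}$ \cite{dingle}. To our knowledge, neither these predictions nor the existence of Hall plateaus in this regime have been proved. We prove both.

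Our starting point is an idea of Butz \cite{butz}, who showed self-averaging of the Wigner transform in the kinetic limit on $\bbZ^3$, without magnetic field. For the dispersion relation $e$, he considers
\begin{equation}
\label{butzint}
\int\frac{\dd k}{|e(k)-\alpha-i\eps|\,|e(k+p)-\beta-i\eps|}.
\end{equation}
This integral is smaller than the trivial bound $\eps^{-1}$ by a power of $\eps$, unless $p$ lies in an exceptional set. That set has volume $\eps^{6/5}$, so that on it one can afford to replace a resolvent by its supremum $\eps^{-1}$.

We apply this dichotomy to the modes of the potential instead of to graphs. The magnetic version of (\ref{butzint}) is the symbol of the covariance of a random matrix whose invertibility decides whether a large box has a spectral gap. On the regular modes this covariance is small. By a theorem of Bandeira, Boedihardjo and van Handel \cite{bbvh}, the spectrum is then close to that of a free semicircular model, which we invert explicitly. The exceptional modes are so few that the supremum bound disposes of them.

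The view of the potential on an energy shell as a random matrix goes back to \cite{mpr,bellissard}. Norm bounds for such matrices at $B=0$ are in \cite{ssw,bourgain,bdh1}. They lose at least logarithms, and therefore cannot reach a fixed value of $\Omega\tau$. Subtracting a self-energy in order to prove localization close to a band edge is familiar from \cite{elgart}, and removing the top eigenvectors of a covariance before applying \cite{bbvh} was done for a discrepancy problem in \cite{bjm}. For the density of states we follow the scheme of Black, Drogin and Hern\'andez \cite{bdh2}.

\vspace{3mm}
Our method gives no localization in the interior of the bands, where it is expected at all but isolated energies. For $B=0$ and uniformly distributed $V_x$, pure point spectrum at all energies is the subject of the recent preprint \cite{openai}, which we do not use.

\section{Main result}
\label{sec_main}
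We write $|x|$ for the maximum norm on $\bbZ^2$, $\Vert\cdot\Vert_p$ for the $\ell^p$ norm, and $\Vert\cdot\Vert$ for the $\ell^2$ or operator norm. The resolvent $(H-z)^{-1}$ has the kernel $G(x,y;z)$. The operator $H_B$ commutes with the magnetic translations. Hence $f(H_B)(x,x)$ is independent of $x$, and $|f(H_B)(x,y)|$ and the law of $|G(x,y;z)|$ depend only on $x-y$. Let $\mu_B$ be the spectral measure of $H_B$ in $\delta_0$, and
\begin{equation}
m_B(z)=\int\frac{\mu_B(\dd t)}{t-z}.
\end{equation}

At $B=0$ the dispersion relation is $e(k)=-2\cos k_1-2\cos k_2$. The measure $\mu_0$ has a distribution function $N_0$ and a density $\nu$, which is smooth and positive on $(-4,0)$. We only consider negative energies; positive ones are reduced to these by conjugating with $(-1)^{x_1+x_2}$. Put $h(E)=\mathrm{p.v.}\int\nu(t)(t-E)^{-1}\dd t$. The Landau levels $E_n$, $n\geq0$, are defined by Onsager's rule
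\begin{equation}
N_0(E_n)=\Big(n+\frac12\Big)\frac{B}{2\pi}.
\end{equation}
We need the following known description of the operator without disorder.

\begin{thm}[Helffer and Sj\"ostrand \cite{hs1,hs2}]
\label{thm_hs}
For every $E_*\in(-4,0)$ there is a $C<\infty$ such that, for small $B$, the spectrum of $H_B$ below $E_*$ is contained in the union of the intervals $[E_n-CB^2,E_n+CB^2]$. Each of these intervals that lies below $E_*$ has $\mu_B$-measure $B/2\pi$.
\end{thm}

This is the Bohr--Sommerfeld rule for the Weyl quantization of $e$ with Planck constant $B$. Every level has one state in each well of $e$, and tunneling between the wells is negligible at this accuracy.

At the level $E_n$, the cyclotron frequency, the scattering time and the dimensionless disorder strength are
\begin{equation}
\label{defa}
\Omega_n=\frac{B}{2\pi\nu(E_n)},\qquad\frac1{\tau_n}=2\pi\lambda^2\nu(E_n),\qquad a_n=\frac{\pi}{2\Omega_n\tau_n}=2\pi^3\nu(E_n)^2\frac{\lambda^2}{B}.
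\end{equation}
We parametrize nearby energies by
\begin{equation}
\caE_n(\zeta)=E_n-\lambda^2h(E_n)+\frac{\Omega_n}{\pi}\zeta,
\end{equation}
so that the bands will be centered at $\zeta\in\pi\bbZ$. Their half-width will be
\begin{equation}
\zeta_a=\arcsin\sqrt a+\sqrt{a(1-a)},\qquad0<a\leq1.
\end{equation}
This function increases from $0$ to $\pi/2$.

Let $P_E$ be the spectral projection of $H$ for $(-\infty,E)$, let $X_1,X_2$ be the position operators, and set
\begin{equation}
\caM_p(E)=\sum_{x}|x|^p\,\bbE|P_E(0,x)|^2.
\end{equation}
If $\caM_2(E)<\infty$, the Hall conductance, in units of the conductance quantum, is the Chern character of $P_E$,
\begin{equation}
\label{defhall}
\sigma_H(E)=4\pi\im\bbE\left\langle X_1P_E\delta_0,P_EX_2P_E\delta_0\right\rangle,
\end{equation}
and it is an integer \cite{bes}. For $\lambda=0$ and $E\notin\spec H_B$ it is given by St\v{r}eda's formula \cite{streda,psb},
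\begin{equation}
\label{streda}
\sigma_H(E)=2\pi\,\partial_B\,\mu_B\big((-\infty,E)\big).
\end{equation}

\begin{thm}
\label{thm_main}
Let $I\subset(-4,0)$ be a compact interval and $\eps>0$. There are $B_0>0$ and $C<\infty$, depending only on $I$, $\eps$ and the law of $V_0$, with the following property. Assume that $0<B<B_0$, $\lambda\geq B$ and $E_n\in I$, and that $a=a_n$ satisfies
\begin{equation}
\label{mainhyp}
a<1,\qquad(1+\eps)\zeta_a\leq\frac\pi2.
\end{equation}
\begin{enumerate}
\item[(i)] For every $E=\caE_n(\zeta)$ with $(1+\eps)\zeta_a\leq|\zeta|\leq\pi-(1+\eps)\zeta_a$,
\begin{equation}
\label{mainloc}
\sup_{\eta\neq0}\bbE|G(x,y;E+i\eta)|^{1/10}\leq C\lambda^{-1}e^{-\lambda^5|x-y|}.
\end{equation}
Almost surely, the spectrum of $H$ in these two intervals is pure point, with exponentially decaying eigenfunctions.
\item[(ii)] At these energies $\sigma_H(E)=n$ if $\zeta<0$, and $\sigma_H(E)=n+1$ if $\zeta>0$.
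\item[(iii)] For every $p>2$,
\begin{equation}
\sup_{|\zeta|\leq(1+\eps)\zeta_a}\caM_p(\caE_n(\zeta))=\infty.
\end{equation}
In particular, the band contains a delocalized energy: in none of its neighborhoods does the left side of (\ref{mainloc}) obey a uniform exponential bound.
\end{enumerate}
\end{thm}

Since $\eps$ is arbitrary, (\ref{mainhyp}) covers every fixed value $\Omega_n\tau_n>\pi/2$. The theorem is uniform as $a\to0$, where the half-width of the band becomes the semicircle radius $2\lambda\sqrt{B/2\pi}$ of \cite{au}. The condition $\lambda\geq B$ only leaves out the range in which the potential is at most of the size of the gap. The intervals in (i) are not spectral gaps. For Gaussian $V$ the spectrum of $H$ is $\bbR$, and for uniformly distributed $V$ it contains $I$ as soon as $\lambda\gg B$.

\begin{cor}
Let $K>\pi/8$ and $B=K\lambda^2$. There is a $c>0$ such that, for small $\lambda$, the Hall conductance takes at least $c\lambda^{-2}$ different values on intervals of localization. Any two such intervals with different values are separated by a delocalized energy.
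\end{cor}
\begin{proof}
As $\nu(E)\to1/4\pi$ for $E\downarrow-4$, there is a compact interval $I$ of positive length on which $2\pi^3\nu^2<K$. It contains at least $c/B$ levels, and (\ref{mainhyp}) holds for all of them with one small $\eps$.
\end{proof}

Theorem \ref{thm_main} is proved in three steps. Section \ref{sec_red} reduces the existence of a gap in a large box to the invertibility of a random matrix. Section \ref{sec_est} proves this invertibility by means of the two-resolvent estimate of Appendix \ref{app_2res}. In Section \ref{sec_proof} we pass to infinite volume and compute $\sigma_H$.

The second result shows that $\pm\zeta_a$ are the true edges of the bands, and it also covers overlapping bands. Let $N(E)=\bbE P_E(0,0)$, and let $\bbH$ be the open upper half-plane.

\begin{thm}
\label{thm_dos}
Let $V$ be Gaussian and $I\subset(-4,0)$ compact. Let $B\to0$, with $\lambda$ and $n$ depending on $B$ in such a way that $E_n\in I$ and $a_n\to a\in(0,\infty)$. Then for $\zeta\in\bbH$,
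\begin{equation}
\label{ando}
\frac{\bbE G(0,0;\caE_n(\zeta))-h(E_n)}{\pi\nu(E_n)}\longrightarrow u_a(\zeta),
\end{equation}
where $u_a(\zeta)$ is the unique solution in $\bbH$ of $u=-\cot(\zeta+au)$. For real $\zeta'<\zeta''$,
\begin{equation}
\label{dosconv}
\frac{2\pi}{B}\big(N(\caE_n(\zeta''))-N(\caE_n(\zeta'))\big)\longrightarrow\frac1\pi\int_{\zeta'}^{\zeta''}\varrho_a(\zeta)\,\dd\zeta,\qquad\varrho_a(\zeta)=\im u_a(\zeta+i0).
\end{equation}
The function $\varrho_a$ is continuous and $\pi$-periodic. For $a\leq1$ it vanishes exactly on $[\zeta_a,\pi-\zeta_a]+\pi\bbZ$, and for $a>1$ it is positive everywhere. Its Fourier series starts with
\begin{equation}
\label{dingle}
\varrho_a(\zeta)=1+2e^{-2a}\cos2\zeta+\dots
\end{equation}
\end{thm}

By (\ref{defa}), $e^{-2a}$ is the Dingle factor. The proof is given in Section \ref{sec_dos}.

From now on $B$ is small. Constants $c,C$ may depend on the compact energy interval, which we enlarge slightly when necessary, on the law of $V_0$, and on $\eps$ or the parameter $\gamma$ below. They do not depend on $B$, $\lambda$ or $n$.

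\section{Reduction to a random matrix}
\label{sec_red}
We label the energies between two bands by points $w$ in a gap of $H_B$.

\begin{defin}
Fix $\gamma\in(0,1)$. A pair $(w,\lambda)$ with $w\in I$ and $\lambda>0$ is \emph{admissible} if
\begin{equation}
\label{adm}
\dist(w,\spec H_B)\geq\gamma\sqrt B\max(\lambda,B),\qquad q:=\lambda^2m_B'(w)\leq1-\gamma.
\end{equation}
Its \emph{energy} is $E=w-\lambda^2m$, where $m=m_B(w)$.
\end{defin}

Admissibility is preserved when $\lambda$ is decreased. The gaps of $H_B$ in $I$ have length at most $CB$, so (\ref{adm}) implies $\lambda\leq C\sqrt B$. By Cauchy--Schwarz, $(\lambda m)^2\leq q<1$.

For an admissible pair let $L=\lceil\lambda^{-5}\rceil$ and $\Lambda=\{x:|x|\leq L\}$. Restricting $H$ to $\Lambda$ would create edge states. Instead we replace the potential outside $\Lambda$ by the self-energy,
\begin{equation}
\tilde H=H_B+\lambda V1_\Lambda-\lambda^2m1_{\Lambda^c},\qquad\text{so that}\qquad\tilde H-E=H_B-w+(\lambda V+\lambda^2m)1_\Lambda.
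\end{equation}
The central estimate of the paper is the following.

\begin{lma}
\label{lem_gap}
For admissible $(w,\lambda)$,
\begin{equation}
\bbP\big(\dist(E,\spec\tilde H)<B^2\big)\leq\exp(-\lambda^{-1/60}).
\end{equation}
\end{lma}

To prepare its proof, define
\begin{equation}
R=\lambda|H_B-w|^{-1},\qquad U=\operatorname{sgn}(H_B-w),\qquad\varphi_x=R^{1/2}\delta_x,\qquad A_x=|\varphi_x\rangle\langle\varphi_x|.
\end{equation}
Then
\begin{equation}
\label{defz}
\tilde H-E=|H_B-w|^{1/2}Z\,|H_B-w|^{1/2},\qquad Z=U+\sum_{x\in\Lambda}(\lambda m+V_x)A_x,
\end{equation}
and
\begin{equation}
\label{ids}
\langle\varphi_x,U\varphi_x\rangle=\lambda m,\qquad\langle\varphi_x,R\varphi_x\rangle=q,\qquad\sum_{x\in\Lambda}A_x\leq R.
\end{equation}
The span of the vectors $\varphi_x$ and $U\varphi_x$, $x\in\Lambda$, reduces $U$ and all $A_x$, and $Z=U$ on its complement. We may therefore treat $Z$ as a matrix of size at most $2|\Lambda|$.

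Let $\rho=(|H_B-w|+B)^{-1}$. The first condition in (\ref{adm}) gives $R\leq C\sqrt B\rho$. Both operators are functions of $H_B$, so Lemmas \ref{lem_clean} and \ref{lem_l4} imply
\begin{equation}
\label{rbounds}
\Vert R\Vert\leq CB^{-1/2},\qquad R(0,0)\leq C\sqrt B\,|\log B|,\qquad\Vert R^{1/2}\psi\Vert_4^4\leq CB^{1/4}\Vert\psi\Vert^4.
\end{equation}
In particular,
\begin{equation}
\label{sigma}
\Big\Vert\sum_{x\in\Lambda}A_x^2\Big\Vert\leq R(0,0)\Vert R\Vert\leq C|\log B|.
\end{equation}

We use three results on random matrices. Let $Y=T_0+\sum_{i\geq1}g_iT_i$ be a finite sum, with self-adjoint $d\times d$ matrices $T_i$ and independent standard Gaussians $g_i$. Let $Y\free=T_0\otimes1+\sum_{i\geq1}T_i\otimes\mathfrak s_i$, with a free semicircular family $(\mathfrak s_i)$. With all sums over $i\geq1$, put
\begin{equation*}
\sigma^2=\Big\Vert\sum T_i^2\Big\Vert,\qquad v^2=\sup_{\tr S^*S\leq1}\sum|\tr T_iS|^2,\qquad\sigma_*^2=\sup_{\Vert\psi\Vert=\Vert\psi'\Vert=1}\sum|\langle\psi,T_i\psi'\rangle|^2.
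\end{equation*}
Note that $\sigma_*\leq v$. The following statements hold for all $t\geq0$, with a universal $C$.
\begin{enumerate}
\item[(M1)] \cite{tropp} $\bbP(\Vert Y-T_0\Vert\geq t)\leq2d\,e^{-t^2/2\sigma^2}$.
\item[(M2)] \cite[Theorem 2.10]{bbvh} With probability at least $1-e^{-t^2}$, every point of $\spec Y$ is within distance $C\big(\sqrt{v\sigma}(\log d)^{3/4}+\sigma_*t\big)$ of $\spec Y\free$.
\item[(M3)] \cite[Theorem 2.6]{bvh} Let $Y'=T_0+\sum g_i'T_i$, where the $g_i'$ are independent, centered, of variance one, and $\Vert g_i'T_i\Vert\leq b$ almost surely. With probability at least $1-de^{-t}$, the Hausdorff distance of $\spec Y$ and $\spec Y'$ is at most $C\big(\sigma_*t^{1/2}+b^{1/3}\sigma^{2/3}t^{2/3}+bt\big)$.
\end{enumerate}

\section{Matrix estimates}
\label{sec_est}
One cannot apply (M2) directly to $Z$. Its parameter $v^2$ is the norm of the matrix
\begin{equation}
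\label{defk}
K_\Lambda(x,y)=\tr A_xA_y=|R(x,y)|^2,\qquad x,y\in\Lambda.
\end{equation}
On the whole lattice this is a convolution, with symbol
\begin{equation}
\label{symbol}
p\mapsto\lambda^2\left\langle\delta_0,|H_B-w|^{-1}e^{ip\cdot X}|H_B-w|^{-1}e^{-ip\cdot X}\delta_0\right\rangle.
\end{equation}
This is the magnetic counterpart of (\ref{butzint}). Its value at $p=0$ is $q$, which is of order one. After inverting the free model, we therefore treat separately the modes on which $K_\Lambda$ is large. In Sections \ref{sub_free} to \ref{sub_bdd} we assume $\lambda\geq B^2$, so that $|\Lambda|\leq CB^{-20}$.

\subsection{The free model}
\label{sub_free}
Let $c_x$, $x\in\Lambda$, be the creation operators on the full Fock space over $\ell^2(\Lambda)$. They satisfy $c_x^*c_y=\delta_{xy}$, and $\mathfrak s_x=c_x+c_x^*$ is a free semicircular family. The factorization in the next proof is of the kind used by Lehner \cite{lehner}.

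\begin{lma}
\label{lem_free}
The operator $Z\free$ is invertible, and $\Vert Z\free^{-1}\Vert\leq C|\log B|$.
\end{lma}
\begin{proof}
Let $\caC=\sum_xA_x\otimes c_x$, and omit factors $\otimes1$. By (\ref{ids}), $\caC^*U\caC=\sum_xA_xUA_x=\lambda m\sum_xA_x$. Since $U^2=1$,
\begin{equation}
\label{factor}
Z\free=U+\caC+\caC^*+\caC^*U\caC=(1+U\caC)^*\,U\,(1+U\caC).
\end{equation}
The map $\Phi(S)=\sum_xA_xUSUA_x$ preserves order, and $(U\caC)^*S(U\caC)=\Phi(S)$. Hence $\Vert(U\caC)^k\Vert^2=\Vert\Phi^k(1)\Vert$. As $U$ commutes with $R$, (\ref{ids}) gives $\Phi(1)\leq R(0,0)R$ and $\Phi(R)\leq qR$. Therefore
\begin{equation}
\Vert(U\caC)^k\Vert^2\leq R(0,0)\Vert R\Vert q^{k-1}\leq C|\log B|(1-\gamma)^{k-1}.
\end{equation}
The Neumann series for $(1+U\caC)^{-1}$ thus converges, with norm at most $C|\log B|^{1/2}$. Now use (\ref{factor}).
\end{proof}

\subsection{Exceptional and regular modes}
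\begin{lma}
\label{lem_gauss}
If $V$ is Gaussian, then $\dist(0,\spec Z)\geq c/|\log B|$ outside an event of probability at most $\exp(-B^{-1/28})$.
\end{lma}
\begin{proof}
Choose a real orthonormal eigenbasis $(o_i)$ of $K_\Lambda$, with eigenvalues $\kappa_i$. Call $i$ \emph{exceptional} if $\kappa_i>B^{1/13}$, and \emph{regular} otherwise. Let $\Pi$ be the projection onto the exceptional $o_i$. By Lemma \ref{lem_2res},
\begin{equation}
\label{excvol}
\Pi(x,x)\leq B^{14/13}\qquad(x\in\Lambda).
\end{equation}
Write $V1_\Lambda=\sum_ig_io_i$ and $T_i=\sum_xo_i(x)A_x$. The $g_i$ are independent standard Gaussians, and
\begin{equation}
Z=Z\reg+Z\exc,\qquad Z\reg=U+\lambda m\sum_xA_x+\sum_{i\text{ regular}}g_iT_i,\qquad Z\exc=R^{1/2}WR^{1/2},
\end{equation}
where $W$ is multiplication by the function $\Pi(V1_\Lambda)$.

For the exceptional part we use only the supremum of the resolvent. Each $W_x$ is a centered Gaussian of variance $\Pi(x,x)$. By (\ref{rbounds}) and (\ref{excvol}), $\Vert R\Vert^2\Pi(x,x)\leq CB^{1/13}$. Consequently
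\begin{equation}
\label{excnorm}
\Vert Z\exc\Vert\leq\Vert R\Vert\max_x|W_x|\leq B^{1/52}
\end{equation}
outside an event of probability $2|\Lambda|\exp(-cB^{-1/26})$. In the same way,
\begin{equation}
\sum_{i\text{ exceptional}}T_i^2=\bbE(Z\exc)^2\leq\Vert R\Vert\,R^{1/2}\,\bbE W^2\,R^{1/2}\leq CB^{1/13}.
\end{equation}
The operators $\tilde c_i=\sum_xo_i(x)c_x$ are the creation operators of the basis $(o_i)$, and we realize $Z\reg\free$ with them. Then $Z\free-Z\reg\free$ is the sum of $T_i\otimes(\tilde c_i+\tilde c_i^*)$ over the exceptional $i$. Since $\Vert\sum T_i\otimes\tilde c_i\Vert^2=\Vert\sum T_i^2\Vert$,
\begin{equation}
\label{freediff}
\Vert Z\free-Z\reg\free\Vert\leq CB^{1/26}.
\end{equation}

For the regular part, $\tr T_iT_j=\kappa_i\delta_{ij}$. By Bessel's inequality the parameters of $Z\reg$ satisfy $\sigma_*^2\leq v^2\leq B^{1/13}$. Moreover $\sigma^2\leq C|\log B|$ by (\ref{sigma}), because the sum of all $T_i^2$ equals $\sum_xA_x^2$. We apply (M2) with $t=B^{-1/52}$. Outside an event of probability $\exp(-B^{-1/26})$, the spectrum of $Z\reg$ is within $CB^{1/52}|\log B|$ of that of $Z\reg\free$.

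This error and the errors (\ref{excnorm}), (\ref{freediff}) are much smaller than $1/|\log B|$. Lemma \ref{lem_free} finishes the proof.
\end{proof}

\subsection{Bounded potentials}
\label{sub_bdd}
\begin{lma}
\label{lem_bdd}
If $V$ is bounded, then $\dist(0,\spec Z)\geq c/|\log B|$ outside an event of probability at most $\exp(-B^{-1/30})$.
\end{lma}
\begin{proof}
We compare $Z$ with its Gaussian version by (M3), with the $A_x$ as coefficients. By (\ref{rbounds}) we may take $b=C\sqrt B|\log B|$, and for unit vectors $\psi,\psi'$,
\begin{equation}
\sum_x|\langle\psi,A_x\psi'\rangle|^2\leq\Vert R^{1/2}\psi\Vert_4^2\,\Vert R^{1/2}\psi'\Vert_4^2\leq CB^{1/4}.
\end{equation}
With (\ref{sigma}) and $t=B^{-1/8}$, the two spectra are within $CB^{1/16}$ of each other, outside an event of probability $2|\Lambda|\exp(-B^{-1/8})$. Now apply Lemma \ref{lem_gauss}.
\end{proof}

\subsection{Proof of Lemma \ref{lem_gap}}
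Let $\Delta=\dist(w,\spec H_B)\geq\gamma B^{3/2}$. If $\lambda\geq B^2$, then (\ref{defz}) and Lemmas \ref{lem_gauss} and \ref{lem_bdd} give
\begin{equation}
\Vert(\tilde H-E)^{-1}\Vert\leq C|\log B|/\Delta\leq B^{-2}
\end{equation}
outside an event of probability $\exp(-B^{-1/30})\leq\exp(-\lambda^{-1/60})$.

If $\lambda<B^2$, then $\Delta\geq\gamma\lambda^{3/4}$. Outside an event of probability $2|\Lambda|\exp(-\lambda^{-2/5}/2)$ we have $|V_x|\leq\lambda^{-1/5}$ on $\Lambda$. There $|\lambda V_x+\lambda^2m|\leq2\lambda^{4/5}\leq\Delta/2$, and so $\dist(E,\spec\tilde H)\geq\Delta/2\geq B^2$. \qed

\section{Proof of the main theorem}
\label{sec_proof}
\subsection{Fractional moments}
We use the finite-volume argument of Aizenman, Schenker, Friedrich and Hundertmark \cite{asfh}. It is written out because we need its dependence on $\lambda$. Fix $s=1/10$. For $\lambda>0$ and $E\in\bbR$ let
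\begin{equation}
\label{defg}
g(x)=\sup_{\eta\neq0}\bbE|G(0,x;E+i\eta)|^s.
\end{equation}
This is an even function of $x$.

\begin{lma}
\label{lem_loc}
If $(w,\lambda)$ is admissible with energy $E$, then
\begin{equation}
\label{locbounds}
g(x)\leq C\lambda^{-1}e^{-\lambda^5|x|}\qquad\text{and}\qquad g(x)\leq CB^{-1}e^{-cB^2|x|}+2e^{-c|x|^{1/350}}.
\end{equation}
\end{lma}
\begin{proof}
Let $z=E+i\eta$ and $\tilde G=(\tilde H-z)^{-1}$. On the event $\dist(E,\spec\tilde H)\geq B^2$, the Combes--Thomas estimate gives $|\tilde G(0,u)|\leq2B^{-2}e^{-cB^2|u|}$. On this event we use
\begin{equation}
G(0,x)=\tilde G(0,x)-\sum_{u\notin\Lambda}\tilde G(0,u)(\lambda V_u+\lambda^2m)G(u,x).
\end{equation}
By Cauchy--Schwarz and (\ref{apriori}), $\bbE|(\lambda V_u+\lambda^2m)G(u,x)|^s\leq C\lambda^{-s}$. Since $B\geq c\lambda^2$ and $B^2L\geq c/\lambda$, the sum over $u$ contributes at most $\lambda^{-C}e^{-c/\lambda}$ to the $s$-th moment. By Cauchy--Schwarz, (\ref{apriori}) and Lemma \ref{lem_gap}, the complementary event contributes at most $C\lambda^{-s}\exp(-\lambda^{-1/60}/2)$. With $\beta=\exp(-\lambda^{-1/70})$ we obtain
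\begin{equation}
\label{initial}
g(x)\leq CB^{-1}e^{-cB^2|x|}+\beta\quad\text{for all }x,\qquad g(x)\leq2\beta\quad\text{for }|x|\geq L.
\end{equation}

Let $D=\{x:|x|\geq L+2\}$, and let $G_\Lambda$, $G_D$ be the resolvents of the restrictions of $H$ to $\Lambda$ and $D$. For $x\in D$, two applications of the resolvent identity give
\begin{equation}
G(0,x)=\sum G_\Lambda(0,u)H(u,u')G(u',y')H(y',y)G_D(y,x).
\end{equation}
The sum has at most $CL^2$ terms. It runs over $u\sim u'$ and $y'\sim y$ with $|u|=L$, $|u'|=|y'|=L+1$ and $|y|=L+2$. The two outer resolvents are independent of each other and of $V_{u'},V_{y'}$. We average the middle one by (\ref{apriori}) and estimate the outer ones by (\ref{depleted}). By (\ref{initial}), $\bbE|G_\Lambda(0,u)|^s\leq C\lambda^{-s}L\beta$. Thus
\begin{equation}
g(x)\leq C\lambda^{-3s}L^4\beta\max_{|y|\leq L+2}g(x-y)\leq\beta^{1/2}\max_{|y|\leq L+2}g(x-y).
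\end{equation}
For $|x|\geq L$ we iterate this $k=\lfloor(|x|-L)/(L+2)\rfloor$ times and then use (\ref{initial}), which yields
\begin{equation}
\label{far}
g(x)\leq2\beta^{1+k/2}\leq2\beta^{|x|/3L}.
\end{equation}
Together with $g\leq C\lambda^{-s}$, this proves the first bound in (\ref{locbounds}). The second follows from (\ref{initial}) for $|x|\leq L$ and from (\ref{far}) for $|x|\geq L$, because $\beta\leq\exp(-cL^{1/350})$.
\end{proof}

\subsection{Admissible energies}
\begin{lma}
\label{lem_adm}
There is a $\gamma>0$, depending only on $I$ and $\eps$, such that every $\caE_n(\zeta)$ in Theorem \ref{thm_main}(i) is the energy of an admissible pair $(w,\lambda)$. The point $w$ lies between $E_n$ and $E_{n+1}$ if $\zeta>0$, and between $E_{n-1}$ and $E_n$ if $\zeta<0$, at distance at least $cB^{3/2}$ from both.
\end{lma}
\begin{proof}
We treat $\zeta>0$; the other case is the same. Let
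\begin{equation}
\label{defpsi}
\Psi(\xi)=\xi+a\cot\xi.
\end{equation}
For real $\xi$ we have $\Psi'(\xi)=1-a/\sin^2\xi\leq1$ and $\Psi(\pi-\xi)=\pi-\Psi(\xi)$. Also $\Psi(\arcsin\sqrt a)=\zeta_a\geq\sqrt a$. By (\ref{mainhyp}), $a\leq1-c$. For small $\gamma_0>0$ there is thus a $\xi_1\in(0,\pi/2)$ with $\sin^2\xi_1=a/(1-2\gamma_0)$, and $\xi_1-\arcsin\sqrt a\leq C\gamma_0\sqrt a$. We fix $\gamma_0$, depending only on $\eps$, such that $\Psi(\xi_1)\leq(1+\eps/2)\zeta_a$.

Let $\xi\in[\xi_1,\pi-\xi_1]$ and $w=E_n+\Omega_n\xi/\pi$. As $\lambda\geq B$,
\begin{equation}
\dist(\xi,\pi\bbZ)\geq\sqrt a\geq c\lambda/\sqrt B\geq c\sqrt B.
\end{equation}
Since $E_{n+1}=E_n+\Omega_n+O(B^2)$, the distance of $w$ from $E_n$, from $E_{n+1}$ and, by Theorem \ref{thm_hs}, from $\spec H_B$ is at least $c\lambda\sqrt B$. Next we use (\ref{cot}), and its derivative obtained from Cauchy's estimate. Since $\pi\lambda^2\nu(E_n)=a\Omega_n/\pi$, they give
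\begin{equation}
\lambda^2m_B'(w)=\frac{a}{\sin^2\xi}+o(1)\leq1-\gamma_0,\qquad w-\lambda^2m_B(w)=\caE_n\big(\Psi(\xi)+o(1)\sqrt a\big),
\end{equation}
uniformly as $B\to0$. So $(w,\lambda)$ is admissible for a small $\gamma$. Its energy is continuous in $\xi$, and therefore takes every value $\caE_n(\zeta)$ with $(1+\eps)\zeta_a\leq\zeta\leq\pi-(1+\eps)\zeta_a$.
\end{proof}

Lemmas \ref{lem_loc} and \ref{lem_adm} prove (\ref{mainloc}). For potentials with a bounded density, such a bound on an interval implies pure point spectrum with exponentially decaying eigenfunctions there \cite{am}. This proves part (i).

\subsection{The Hall conductance}
For $\lambda>0$, a fixed $E$ is almost surely not an eigenvalue of $H$, by Wegner's estimate. Hence
\begin{equation}
P_E(0,x)=-\frac1{2\pi}\int_\bbR G(0,x;E+i\eta)\,\dd\eta\qquad(x\neq0).
\end{equation}
For $|\eta|\leq8$ we use $|G(0,x)|\leq|\eta|^{s-1}|G(0,x)|^s$. For $|\eta|>8$, expanding in $H_B$ gives $|G(0,x)|\leq2|\eta|^{-1}(4/|\eta|)^{|x|}$. As in \cite{ag}, it follows that
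\begin{equation}
\label{fermi}
\bbE|P_E(0,x)|^2\leq\bbE|P_E(0,x)|\leq Cg(x)+C2^{-|x|}.
\end{equation}
The next lemma is the usual stability argument \cite{bes,ag,gks}.

\begin{lma}
\label{lem_path}
Let $(\lambda_t,E_t)$, $0\leq t\leq1$, be a continuous path with $\lambda_t\geq0$, such that $E_t\notin\spec H_B$ whenever $\lambda_t=0$. If $\caM_p$ is bounded along the path for some $p>2$, then $\sigma_H$ is constant along it.
\end{lma}
\begin{proof}
Let $P_t$ be the Fermi projection, and let $t'\to t$. The finitely supported vectors form a common core, so $H_B+\lambda_{t'}V-E_{t'}$ converges in the strong resolvent sense. Almost surely $0$ is not an eigenvalue of the limit, and then $P_{t'}\to P_t$ strongly. Thus $\bbE|P_{t'}(x,0)-P_t(x,0)|^2\to0$ for every $x$. The bound on $\caM_p$ controls large $x$, so $\bbE\Vert X_j(P_{t'}-P_t)\delta_0\Vert^2\to0$. By dominated convergence, (\ref{defhall}) is continuous in $t$. Being an integer, it is constant.
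\end{proof}

To prove (ii), take $w$ from Lemma \ref{lem_adm} and consider the path
\begin{equation}
\lambda_t=t\lambda,\qquad E_t=w-\lambda_t^2m_B(w).
\end{equation}
For $t>0$ the pair $(w,\lambda_t)$ is admissible with energy $E_t$. The second bound in (\ref{locbounds}) does not involve the coupling, so by (\ref{fermi}) $\caM_3$ is bounded for $t>0$. It is finite at $t=0$, since $w$ lies in a gap of $H_B$. By Lemma \ref{lem_path} we may compute $\sigma_H$ at $t=0$. If $\zeta>0$, Theorem \ref{thm_hs} gives $\mu_{B'}((-\infty,w))=(n+1)B'/2\pi$ for all $B'$ near $B$, and (\ref{streda}) yields $\sigma_H=n+1$. If $\zeta<0$ we get $n$.

By (ii), $\sigma_H$ has different values at $\caE_n(\pm(1+\eps)\zeta_a)$. Lemma \ref{lem_path}, applied at fixed $\lambda$, shows that $\caM_p$ is unbounded in between. The last assertion of (iii) follows from (\ref{fermi}) and compactness. Theorem \ref{thm_main} is proved.

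\section{Density of states}
\label{sec_dos}
We turn to Theorem \ref{thm_dos}. Now $\lambda^2$ is comparable to $B$, and constants may depend on $a$ and $\zeta$. Fix $\zeta\in\bbH$ and write $z=\caE_n(\zeta)=w+i\eta$, so that $cB\leq\eta\leq CB$. Put $G=(H-z)^{-1}$ and $\bar m=\bbE G(0,0)$. As in \cite{bdh2}, we first bound an $\ell^4$ norm and then use the Poincar\'e inequality.

Let $\eta_0=B^{99/100}$, $z_0=w+i\eta_0$ and $\rho_0=|H_B-z_0|^{-1}$. Then $\rho_0\leq C(|H_B-w|+B)^{-1}$. Let $V'$ be the restriction of $V$ to $|x|\leq B^{-2}$, and let $G'(\cdot)$ be the resolvent of $H_B+\lambda V'$. The Gaussian matrix $\lambda\rho_0^{1/2}V'\rho_0^{1/2}$ has size at most $CB^{-4}$, and
\begin{equation}
\sigma^2\leq\lambda^2\rho_0(0,0)\Vert\rho_0\Vert\leq CB^{1/100}|\log B|.
\end{equation}
By (M1) its norm is at most $1/2$ outside an event of probability $\exp(-B^{-1/200})$. Since $\rho_0(H_B-z_0)$ is unitary, we then have $G'(z_0)=\rho_0^{1/2}S_0\rho_0^{1/2}$ with $\Vert S_0\Vert\leq2$. The identity
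\begin{equation}
G'(z)=G'(z_0)+(z-z_0)G'(z_0)^2+(z-z_0)^2G'(z_0)G'(z)G'(z_0)
\end{equation}
shows that $G'(z)=\rho_0^{1/2}S\rho_0^{1/2}$ with $\Vert S\Vert\leq C\eta_0/\eta\leq CB^{-1/100}$. To this expression and its adjoint we apply Lemmas \ref{lem_clean} and \ref{lem_l4}. On the remaining event we use $\Vert G'(z)\Vert\leq1/\eta$. Finally $G\delta_0-G'(z)\delta_0=-\lambda G(V-V')G'(z)\delta_0$. By the Combes--Thomas estimate, all moments of the norm of this vector are smaller than any power of $B$, and likewise for the adjoints. Altogether,
\begin{equation}
\label{dosapriori}
|\bar m|\leq B^{-1/50},\qquad\bbE\Vert G\delta_0\Vert_4^4+\bbE\Vert G^*\delta_0\Vert_4^4\leq B^{-4/5}.
\end{equation}
The Gaussian Poincar\'e inequality now gives
\begin{equation}
\label{var}
\bbE|G(0,0)-\bar m|^2\leq\lambda^2\sum_x\bbE|G(0,x)G(x,0)|^2\leq CB^{1/5}.
\end{equation}

Let $z'=z+\lambda^2\bar m$ and $M=(H_B-z')^{-1}$. Then $\im z'\geq\eta$ and $z'-z\to0$, so $\im m_B(z')\leq C$ by (\ref{interval}). Gaussian integration by parts in $G=M-M(\lambda V+\lambda^2\bar m)G$ yields
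\begin{equation}
\bar m-m_B(z')=\lambda^2\sum_xM(0,x)\,\bbE\big[(G(x,x)-\bar m)G(x,0)\big].
\end{equation}
We have $\sum_x|M(0,x)|^2\leq\im m_B(z')/\eta$ and $\sum_x\bbE|G(x,0)|^2=\im\bar m/\eta$. With Cauchy--Schwarz, (\ref{dosapriori}) and (\ref{var}),
\begin{equation}
\label{sce}
|\bar m-m_B(z')|\leq CB^{1/10}(\im\bar m)^{1/2}\longrightarrow0.
\end{equation}
Hence $\im\bar m\leq C$ and $cB\leq\im z'\leq CB$. Formula (\ref{cot}), used at the level nearest to $z'$, shows that $m_B(z')$ is bounded. By (\ref{sce}), so is $\bar m$.

Let $u$ denote the left side of (\ref{ando}). It is bounded, and $z'=E_n+\Omega_n(\zeta+a_nu)/\pi$. By (\ref{cot}) and (\ref{sce}),
\begin{equation}
u=-\cot(\zeta+a_nu)+o(1).
\end{equation}
For any limit point of $u$, the number $\xi=\zeta+au$ is therefore a fixed point of $\xi\mapsto\zeta-a\cot\xi$ in $\bbH$. This is a holomorphic self-map of $\bbH$ other than the identity, so it has at most one fixed point. This proves (\ref{ando}), including existence and uniqueness of $u_a$.

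The boundary values of $u_a$ are found as in \cite{biane}. The function (\ref{defpsi}) satisfies
\begin{equation}
\im\Psi(x+iy)=y\Big(1-a\sum_{j\in\bbZ}|x+iy-\pi j|^{-2}\Big).
\end{equation}
Let $y_a(x)$ be the infimum of the $y>0$ for which the bracket is positive. It is continuous and $\pi$-periodic. Since $\sum_j(x-\pi j)^{-2}=1/\sin^2x$, it is positive exactly when $\sin^2x<a$. By what we just proved, $\Psi$ maps the region $y>y_a(x)$ bijectively onto $\bbH$, with inverse $\zeta\mapsto\zeta+au_a(\zeta)$. By Carath\'eodory's theorem this extends to a homeomorphism of the boundaries. The region stays away from the poles of the cotangent. So $u_a$ is bounded and continuous up to $\bbR$, and
\begin{equation}
\varrho_a\big(\Psi(x+iy_a(x))\big)=y_a(x)/a.
\end{equation}
The zeros of $\varrho_a$ are thus the points $\Psi(x)$ with $\sin^2x\geq a$, as claimed.

Up to normalization, the imaginary part of the left side of (\ref{ando}) is the Poisson integral of the rescaled measure $\dd N$. Pointwise convergence of positive harmonic functions implies vague convergence of their boundary measures, which gives (\ref{dosconv}).

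By uniqueness, $u_a$ is $\pi$-periodic, and hence a power series in $e^{2i\zeta}$. We have $-\cot\xi=i(1+e^{2i\xi})/(1-e^{2i\xi})$. Letting $\im\zeta\to\infty$ in the equation for $u_a$ therefore gives $u_a=i+2ie^{-2a}e^{2i\zeta}+O(e^{-4\im\zeta})$. This is (\ref{dingle}). \qed

\appendix
\section{Basic estimates}
\begin{lma}
\label{lem_clean}
For $w\in I$ and $\delta\geq B$,
\begin{equation}
\label{interval}
\mu_B([w-\delta,w+\delta])\leq C\delta,\qquad\text{and hence}\qquad\int\frac{\mu_B(\dd t)}{|t-w|+B}\leq C|\log B|.
\end{equation}
As $B\to0$,
\begin{equation}
\label{cot}
m_B\Big(E_n+\frac{\Omega_n}{\pi}\xi\Big)=h(E_n)-\pi\nu(E_n)\cot\xi+\frac{o(1)}{\dist(\xi,\pi\bbZ)},
\end{equation}
uniformly for $E_n\in I$ and for $\xi$ in a bounded subset of $\bbC$ with $\dist(\xi,\pi\bbZ)\geq B^{3/4}$.
\end{lma}
\begin{proof}
Choose $E_*$ between $\max I$ and $0$. For $\delta$ below a small constant, (\ref{interval}) follows from Theorem \ref{thm_hs}. For larger $\delta$ it is trivial.

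Let $z=E_n+\Omega_n\xi/\pi$ and fix a large integer $k$. Define $t_\pm$ by $N_0(t_-)=(n-k)B/2\pi$ and $N_0(t_+)=(n+k+1)B/2\pi$. Then $t_\pm=E_n\pm(k+\frac12)\Omega_n+O_k(B^2)$. On $[t_-,t_+]$ the measure $\mu_B$ consists of masses $B/2\pi=\nu(E_n)\Omega_n$ within $O_k(B^2)$ of the points $E_n+j\Omega_n$, $|j|\leq k$. Their contribution to $m_B(z)$ is
\begin{equation}
\sum_{|j|\leq k}\frac{\pi\nu(E_n)}{\pi j-\xi}+\frac{O_k(B)}{\dist(\xi,\pi\bbZ)^2}=-\pi\nu(E_n)\cot\xi+O(1/k)+\frac{O_k(B^{1/4})}{\dist(\xi,\pi\bbZ)}.
\end{equation}

The distribution functions of $\mu_B$ and $\mu_0$ agree at $t_\pm$ and differ by $O(B)$ below $E_*$. They differ by $o(1)$ everywhere, because the moments of $\mu_B$ converge to those of $\mu_0$. After an integration by parts, replacing $\mu_B$ by $\mu_0$ outside $[t_-,t_+]$ therefore costs $O(1/k)+o(1)$. Replacing $z$ by $E_n$ there costs the same. What remains is $h(E_n)+o(1)$. Let first $B\to0$ and then $k\to\infty$.
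\end{proof}

For $D\subset\bbZ^2$ let $G_D$ be the resolvent, at a non-real point, of the restriction of $H$ to $D$. Write $\bbE_{u,y}$ for the average over $V_u$ and $V_y$ alone. The a priori bound of \cite{am,asfh} states that, for $0<t<1$ and $u,y\in D$,
\begin{equation}
\label{apriori}
\bbE_{u,y}|G_D(u,y)|^t\leq C_t\lambda^{-t},
\end{equation}
where $C_t$ depends only on $t$ and the supremum of the single-site density. The following is a version of the decoupling lemma of \cite{asfh}.

\begin{lma}
Let $s=1/10$, let $g$ be given by (\ref{defg}), and let $\partial D$ be the set of sites outside $D$ that have a neighbor in $D$. For $u,x\in D$ and the spectral parameter $E+i\eta$, $\eta\neq0$,
\begin{equation}
\label{depleted}
\max\big(\bbE|G_D(u,x)|^s,\ \bbE|G_D(x,u)|^s\big)\leq g(x-u)+C\lambda^{-s}\sum_{y'\in\partial D}g(x-y').
\end{equation}
\end{lma}
\begin{proof}
By taking adjoints it suffices to consider $G_D(u,x)$. The resolvent identity reads
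\begin{equation}
G_D(u,x)=G(u,x)+\sum_{y\in D,\ y'\in\partial D,\ y\sim y'}G_D(u,y)H(y,y')G(y',x).
\end{equation}
In view of Cauchy--Schwarz and (\ref{apriori}), we only have to show that $F=G(y',x)$ satisfies
\begin{equation}
\label{revholder}
\big(\bbE_{u,y}|F|^{2s}\big)^{1/2}\leq C\,\bbE_{u,y}|F|^s.
\end{equation}

By Cramer's rule for a perturbation of rank at most two, $F=P/Q$ with complex polynomials $P,Q$ of degree at most two in $V_u,V_y$. We may assume $P\neq0$. Let $[P]$ be the $L^2$ norm of $P$ for the standard Gaussian measure. For that measure, the Carbery--Wright inequality \cite{cw}, applied to the real or imaginary part, bounds the probability of $|P|\leq t[P]$ by $C\sqrt t$. Our single-site density is at most a constant times the Gaussian one, and $4s<1/2$. Hence $\bbE_{u,y}|P|^{\pm4s}\leq C[P]^{\pm4s}$, and the same holds for $Q$. By Cauchy--Schwarz,
\begin{equation}
\bbE_{u,y}|F|^{\pm2s}\leq C\big([P]/[Q]\big)^{\pm2s}.
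\end{equation}
Jensen's inequality $\bbE_{u,y}|F|^s\geq(\bbE_{u,y}|F|^{-2s})^{-1/2}$ now gives (\ref{revholder}).
\end{proof}

\section{Two-resolvent estimate}
\label{app_2res}
In a magnetic field there is no Fourier representation of (\ref{symbol}), so the level-set computation of \cite{butz} is not available. We work in position space instead. On squares of side $B^{-1/2}$ the field is a small perturbation, and the curvature of the Fermi curve can be used. A commutator estimate shows that no single square carries much mass.

\begin{lma}
\label{lem_l4}
Let $w\in I$ and $\rho=(|H_B-w|+B)^{-1}$. For all $\psi\in\ell^2(\bbZ^2)$,
\begin{equation}
\Vert\rho^{1/2}\psi\Vert_4^4\leq CB^{-3/4}\Vert\psi\Vert^4.
\end{equation}
\end{lma}
\begin{proof}
Put $r=B^{-1/2}$ and $Q_j=\{x:|x|\leq jr\}$. We first consider a unit vector $\psi$ in the spectral subspace of $H_B$ for $[w-\delta,w+\delta]$, where $B\leq\delta\leq1/r$.

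\emph{Mass in a square.} Write $H_B=-\sum_{j=1}^2(S_j+S_j^*)$, where $S_j$ is the part of (\ref{ham}) that takes the value of $\psi$ at the next site in direction $j$. The $S_j$ are unitary and commute up to a phase $e^{\pm iB}$. The currents $J_j=-i(S_j-S_j^*)$ therefore satisfy $\Vert[H_B,J_j]\Vert\leq CB$. For $f(t)=\arctan(t/r)$ we have $|f''|\leq CB$, so $i[H_B,f(X_j)]=f'(X_j)J_j+O(B)$ in norm. It follows that
\begin{equation}
i[H_B-w,J_jf(X_j)]=J_jf'(X_j)J_j+O(B).
\end{equation}
The expectation of the left side in $\psi$ is $O(\delta)$. As $f'\geq0$ everywhere and $f'(x_j)\geq c/r$ on $Q_4$,
\begin{equation}
\label{current}
\Vert1_{Q_4}J_j\psi\Vert^2\leq Cr\delta.
\end{equation}

Let $0\leq\chi\leq1$ equal $1$ on $Q_3$, vanish outside $Q_4$, and have Lipschitz constant $C/r$. On $Q_5$ the phases in (\ref{ham}) are $1+O(1/r)$. Let $J_j^0$ be the current at $B=0$, with symbol $2\sin k_j$. Then
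\begin{equation}
\label{freeze}
\Vert J_j^0\chi-\chi J_j\Vert+\Vert H_0\chi-\chi H_B\Vert\leq C/r.
\end{equation}
The critical values of $e$ are $0$ and $\pm4$, so $\sum_j(J_j^0)^2+(H_0-w)^2\geq c$. We apply this to $\chi\psi$ and use (\ref{current}) and (\ref{freeze}), to get $\Vert\chi\psi\Vert^2\leq C(r\delta+\delta^2+r^{-2})\leq Cr\delta$. Magnetic translations preserve the spectral subspace, so for every $y\in\bbZ^2$
\begin{equation}
\label{mass}
\Vert1_{y+Q_3}\psi\Vert^2\leq Cr\delta.
\end{equation}

\emph{Curvature.} For $t$ in a compact subset of $(-4,0)$, the curves $\{e=t\}$ are smooth and closed, and their curvature is bounded away from zero. The Stein--Tomas theorem \cite{stein} says that the Fourier transform of an $L^2$ density on such a curve is in $L^6(\bbR^2)$, with a uniform bound. The same holds in $\ell^6(\bbZ^2)$, because the frequencies lie in a bounded set. For $\phi\in\ell^2(\bbZ^2)$, we treat the frequencies with $|e-w|\leq c$ by the coarea formula and the others by $\Vert\cdot\Vert_6\leq\Vert\cdot\Vert$. This gives
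\begin{equation}
\Vert\phi\Vert_6\leq C\int_{|t-w|\leq c}\Vert\widehat\phi\Vert_{L^2(\{e=t\})}\,\dd t+C\Vert(H_0-w)\phi\Vert.
\end{equation}
By Cauchy--Schwarz with the weight $r(t-w)^2+1/r$, whose reciprocal has integral $\pi$,
\begin{equation}
\label{st}
\Vert\phi\Vert_6^2\leq C\big(r\Vert(H_0-w)\phi\Vert^2+r^{-1}\Vert\phi\Vert^2\big).
\end{equation}

Take $\phi=\tilde\chi\psi$, with a cutoff $\tilde\chi$ as above that equals $1$ on $Q_1$ and vanishes outside $Q_2$. The operator $H_0\tilde\chi-\tilde\chi H_B$ has norm at most $C/r$ and only involves sites in $Q_3$. After a magnetic translation, (\ref{st}) becomes
\begin{equation}
\Vert1_{y+Q_1}\psi\Vert_6^2\leq Cb_y,\qquad b_y=r\Vert1_{y+Q_3}(H_B-w)\psi\Vert^2+r^{-1}\Vert1_{y+Q_3}\psi\Vert^2.
\end{equation}
Let $y$ run through $\lfloor r\rfloor\bbZ^2$. By (\ref{mass}) and $r\delta\leq1$ we have $b_y\leq C\delta$. The squares have bounded overlap, so $\sum_yb_y\leq C(r\delta^2+1/r)\leq C/r$. Thus $\Vert\psi\Vert_6^6\leq C\delta^2/r$, and
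\begin{equation}
\label{thin}
\Vert\psi\Vert_4^4\leq\Vert\psi\Vert\,\Vert\psi\Vert_6^3\leq CB^{1/4}\delta.
\end{equation}

\emph{Summation.} For a unit vector $\psi$ in the spectral subspace of a window with $\delta>1/r$, (\ref{interval}) gives $\Vert\psi\Vert_4^4\leq\Vert\psi\Vert_\infty^2\leq C\delta$. We decompose the spectrum according to the dyadic size $\delta=2^jB$, $j\geq0$, of $|H_B-w|+B$. With (\ref{thin}), the norm of $\rho^{1/2}$ from $\ell^2$ to $\ell^4$ is at most
\begin{equation*}
C\sum_{\delta\leq\sqrt B}B^{1/16}\delta^{-1/4}+C\sum_{\delta>\sqrt B}\delta^{-1/4}\leq CB^{-3/16}.\qedhere
\end{equation*}
\end{proof}

\begin{lma}
\label{lem_2res}
Let $(w,\lambda)$ be admissible and let $\Lambda\subset\bbZ^2$ be arbitrary. The spectral projection $\Pi$ of the operator (\ref{defk}) for $(B^{1/13},\infty)$ satisfies $\Pi(x,x)\leq B^{14/13}$ for all $x\in\Lambda$.
\end{lma}
\begin{proof}
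We have $\Pi\leq B^{-2/13}K_\Lambda^2$. By (\ref{rbounds}),
\begin{equation}
K_\Lambda^2(x,x)\leq\sum_y|R(x,y)|^4=\Vert R^{1/2}\varphi_x\Vert_4^4\leq CB^{1/4}R(0,0)^2\leq CB^{5/4}|\log B|^2.
\end{equation}
The claim follows because $\frac54-\frac2{13}>\frac{14}{13}$.
\end{proof}

For $\Lambda=\bbZ^2$ the lemma says that (\ref{symbol}) is at most $B^{1/13}$ outside a set of momenta of relative volume $B^{14/13}$. As in \cite{butz}, what matters is that this volume is smaller, by a power, than the width $B$ of the energy shell.

\begin{thebibliography}{99}
\bibitem{ag} M.~Aizenman and G.~M. Graf, Localization bounds for an electron gas, \emph{J. Phys. A} 31 (1998).
\bibitem{am} M.~Aizenman and S.~Molchanov, Localization at large disorder and at extreme energies: an elementary derivation, \emph{Comm. Math. Phys.} 157 (1993).
\bibitem{asfh} M.~Aizenman, J.~H. Schenker, R.~M. Friedrich and D.~Hundertmark, Finite-volume fractional-moment criteria for Anderson localization, \emph{Comm. Math. Phys.} 224 (2001).
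\bibitem{ando} T.~Ando, Theory of quantum transport in a two-dimensional electron system under magnetic fields IV, \emph{J. Phys. Soc. Japan} 37 (1974).
\bibitem{au} T.~Ando and Y.~Uemura, Theory of quantum transport in a two-dimensional electron system under magnetic fields I, \emph{J. Phys. Soc. Japan} 36 (1974).
\bibitem{bbvh} A.~S. Bandeira, M.~T. Boedihardjo and R.~van Handel, Matrix concentration inequalities and free probability, \emph{Invent. Math.} 234 (2023).
\bibitem{bjm} N.~Bansal, H.~Jiang and R.~Meka, Resolving matrix Spencer conjecture up to poly-logarithmic rank, \emph{Proc. STOC} (2023).
\bibitem{bh} S.~Becker and R.~Han, Density of states and delocalization for discrete magnetic random Schr\"odinger operators, \emph{Int. Math. Res. Not.} (2022).
\bibitem{bellissard} J.~Bellissard, Random matrix theory and the Anderson model, \emph{J. Stat. Phys.} 116 (2004).
\bibitem{bes} J.~Bellissard, A.~van Elst and H.~Schulz-Baldes, The noncommutative geometry of the quantum Hall effect, \emph{J. Math. Phys.} 35 (1994).
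\bibitem{biane} P.~Biane, On the free convolution with a semi-circular distribution, \emph{Indiana Univ. Math. J.} 46 (1997).
\bibitem{bdh1} A.~Black, R.~Drogin and F.~Hern\'andez, Tail bounds for the Dyson series of random Schr\"odinger equations, arXiv:2502.02566.
\bibitem{bdh2} A.~Black, R.~Drogin and F.~Hern\'andez, Self-consistent equations and quantum diffusion for the Anderson model, arXiv:2506.06468.
\bibitem{bourgain} J.~Bourgain, On random Schr\"odinger operators on $\bbZ^2$, \emph{Discrete Contin. Dyn. Syst.} 8 (2002).
\bibitem{bvh} T.~Brailovskaya and R.~van Handel, Universality and sharp matrix concentration inequalities, \emph{Geom. Funct. Anal.} 34 (2024).
\bibitem{butz} M.~Butz, Dynamical self-averaging for a lattice Schr\"odinger equation with weak random potential, arXiv:1312.6979.
\bibitem{cw} A.~Carbery and J.~Wright, Distributional and $L^q$ norm inequalities for polynomials over convex bodies in $\bbR^n$, \emph{Math. Res. Lett.} 8 (2001).
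\bibitem{ch} J.-M. Combes and P.~D. Hislop, Landau Hamiltonians with random potentials: localization and the density of states, \emph{Comm. Math. Phys.} 177 (1996).
\bibitem{dingle} R.~B. Dingle, Some magnetic properties of metals II, \emph{Proc. Roy. Soc. London A} 211 (1952).
\bibitem{elgart} A.~Elgart, Lifshitz tails and localization in the three-dimensional Anderson model, \emph{Duke Math. J.} 146 (2009).
\bibitem{gkm} F.~Germinet, A.~Klein and B.~Mandy, Dynamical delocalization in random Landau Hamiltonians with unbounded random couplings, \emph{Contemp. Math.} 500 (2009).
\bibitem{gks} F.~Germinet, A.~Klein and J.~H. Schenker, Dynamical delocalization in random Landau Hamiltonians, \emph{Ann. of Math.} 166 (2007).
\bibitem{hs1} B.~Helffer and J.~Sj\"ostrand, Analyse semi-classique pour l'\'equation de Harper, \emph{M\'em. Soc. Math. France} 34 (1988).
\bibitem{hs2} B.~Helffer and J.~Sj\"ostrand, On diamagnetism and de Haas--van Alphen effect, \emph{Ann. Inst. H. Poincar\'e Phys. Th\'eor.} 52 (1990).
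\bibitem{kunz} H.~Kunz, The quantum Hall effect for electrons in a random potential, \emph{Comm. Math. Phys.} 112 (1987).
\bibitem{lehner} F.~Lehner, Computing norms of free operators with matrix coefficients, \emph{Amer. J. Math.} 121 (1999).
\bibitem{mpr} J.~Magnen, G.~Poirot and V.~Rivasseau, The Anderson model as a matrix model, \emph{Nuclear Phys. B Proc. Suppl.} 58 (1997).
\bibitem{openai} OpenAI, Pure-point spectrum for the two-dimensional Anderson model at every positive disorder, preprint (2026), github.com/openai/math.
\bibitem{psb} E.~Prodan and H.~Schulz-Baldes, \emph{Bulk and Boundary Invariants for Complex Topological Insulators}, Springer, 2016.
\bibitem{rs} M.~E. Raikh and T.~V. Shahbazyan, High Landau levels in a smooth random potential for two-dimensional electrons, \emph{Phys. Rev. B} 47 (1993).
\bibitem{ssw} W.~Schlag, C.~Shubin and T.~Wolff, Frequency concentration and location lengths for the Anderson model at small disorders, \emph{J. Anal. Math.} 88 (2002).
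\bibitem{stein} E.~M. Stein, \emph{Harmonic Analysis}, Princeton University Press, 1993.
\bibitem{streda} P.~St\v{r}eda, Theory of quantised Hall conductivity in two dimensions, \emph{J. Phys. C} 15 (1982).
\bibitem{tropp} J.~A. Tropp, User-friendly tail bounds for sums of random matrices, \emph{Found. Comput. Math.} 12 (2012).
\bibitem{wang} W.-M. Wang, Microlocalization, percolation, and Anderson localization for the magnetic Schr\"odinger operator with a random potential, \emph{J. Funct. Anal.} 146 (1997).
\end{thebibliography}

\end{document}
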